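# Group invariant Peano curves for free-by-cyclic groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This article concerns equivariant maps from the circle onto the boundary of a hyperbolic group. We show that such maps exist, up to finite index, for the mapping torus of every atoroidal automorphism of a free group. The circle is obtained by walking around a dendrite, and this can be done equivariantly because the branch points of the dendrite are periodic. As a consequence these groups virtually act on the circle by $C^{1+\alpha}$ diffeomorphisms, and their geodesic flows are finite-to-one factors of Anosov flows in closed $3$-manifolds. Finally we exhibit closed negatively curved manifolds for which no such map exists, even in finite covers.

Let $G$ be a hyperbolic group. An *invariant Peano curve* for $G$ is an action of $G$ on the circle together with a continuous equivariant map $\gamma:S^1\to\partial G$. Cannon and Thurston [CT] discovered these maps for fibered hyperbolic $3$-manifolds. Further examples come from quasigeodesic flows [Fe2, Fr] and from zippers [CL1, CL2]. Mitra [Mi1] extended the original construction to hyperbolic extensions of closed surface groups. Recently Fenley, Mann and Potrie [FMP] used invariant Peano curves to disprove Verjovsky's conjecture on codimension one Anosov flows, and they raised the problem of classifying these curves.

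In all of these examples the circle is supplied by a surface or a $3$-manifold. The free group counterpart of a fibered hyperbolic $3$-manifold is the group $G=F\rtimes_\varphi\mathbb Z$, where $F$ is free of finite rank and $\varphi$ is atoroidal. These are exactly the hyperbolic free-by-cyclic groups [Bri]. They are not $3$-manifold groups, and $\partial G$ is the Menger curve when $\varphi$ is fully irreducible [KK]. Mitra's theorem gives an equivariant map onto $\partial G$, but its domain is the Cantor set $\partial F$. We prove that the theorem of Cannon and Thurston nevertheless holds for these groups in its original form.

**Theorem A.** *Let $G=F\rtimes_\varphi\mathbb Z$ be hyperbolic, with $F$ free of finite rank at least two. Then a finite index subgroup of $G$ acts faithfully and minimally on the circle, preserving orientation, and there is an equivariant, continuous, uniformly finite-to-one surjection $S^1\to\partial G$.*

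No irreducibility of $\varphi$ is assumed. By [Wi, Ag, DL, Ki], the generic group with two generators and one relator is hyperbolic and virtually free-by-cyclic, so it is covered as well.

The proof starts from a dendrite on which $G$ acts, provided by Field [Fi]. This dendrite has no preferred embedding in the plane. To give it one equivariantly we have to control its branch points, and we do this for any hyperbolic group. A map is *light* if it is nonconstant on every connected set with more than one point.

**Theorem B.** *Let $G$ be a torsion free, nonelementary hyperbolic group acting on a dendrite $D$. Let $f:D\to\partial G$ be continuous, equivariant and light. Then $f$ is uniformly finite-to-one and the points of $D$ have uniformly bounded order. There are finitely many orbits of branch points, and each branch point has infinite cyclic stabilizer.*

The last assertion is proved by a recurrence argument of the kind Fenley [Fe1] used for branching leaves of Anosov foliations. Finiteness of branching for isometric actions of free groups on $\mathbb R$-trees is due to Gaboriau and Levitt [GL]. Bounds on the fibers of Cannon–Thurston maps in related settings are in [KL, Gh, BHLM, FMP].

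Consider the following weak form of separability of cyclic subgroups:

$(*)$ for each $h\neq1$ in $G$ and each $m\ge1$, some finite index subgroup of $G$ meets $\langle h\rangle$ only in powers of $h^m$.

**Theorem C.** *Let $G$ be a torsion free, nonelementary hyperbolic group satisfying $(*)$. Suppose $G$ acts on a dendrite which has a continuous equivariant map to $\partial G$. Then the conclusion of Theorem A holds for $G$.*

Walking around a tree is an old device. Calegari and Loukidou [CL1] use it for zippers, where the cyclic orders come from the ambient $2$-sphere. For trees associated to particular substitutions it was used in [BJ, CM] to produce interval exchanges. What is added here is an action of the whole group, with no ambient surface.

An argument of Tholozan, in the form used in [FMP], then improves the regularity.

**Corollary D.** *The actions in Theorems A and C are topologically conjugate to actions by $C^{1+\alpha}$ diffeomorphisms, for some $\alpha>0$.*

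Taking two copies of the circle we obtain Anosov flows from automorphisms of free groups.

**Theorem E.** *Let $G$ be as in Theorem A. There is a smooth transitive Anosov flow in a closed orientable $3$-manifold $M$, and a continuous, uniformly finite-to-one map from $M$ onto the geodesic flow space of $G$, which sends orbits onto orbits.*

Every closed hyperbolic $3$-manifold virtually fibers [Ag], so it virtually has an invariant Peano curve. This fails for negatively curved manifolds in general.

**Theorem F.** *Let $G$ be a torsion free, nonelementary hyperbolic group with $\chi(G)\ne0$. For any orientation preserving invariant Peano curve, the Euler class of the action has infinite order in $H^2(G;\mathbb Z)$. In particular, no finite cover of a closed Cayley hyperbolic manifold has an invariant Peano curve.*

These results do not complete the classification. We do not know whether passing to a finite index subgroup is necessary in Theorem A. We also construct no example whose boundary is a sphere of dimension three or more, which is the case relevant to Verjovsky's conjecture in higher dimensions.

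Section 2 collects background. Theorem B is proved in section 3, and Theorems C and A in section 4. Sections 5, 6 and 7 contain the proofs of Corollary D, Theorem E and Theorem F.

## 2. Background

Throughout, $G$ is a torsion free, nonelementary hyperbolic group. It acts faithfully and minimally on $\partial G$, and the stabilizer of a boundary point is trivial or infinite cyclic. By minimality, any continuous equivariant map from a nonempty compact $G$-space to $\partial G$ is onto.

### The boundary

Fix a left invariant, roughly geodesic metric in $G$, quasi-isometric to a word metric, which is *strongly hyperbolic* [NS]. After rescaling, the Gromov product based at the identity extends continuously to $G\cup\partial G$ and satisfies
$$e^{-(p|q)}\le e^{-(p|o)}+e^{-(o|q)}.$$
Thus $\rho(\xi,\eta)=e^{-(\xi|\eta)}$ is a metric in $\partial G$, bounded by $1$. Put
$$|g'|(\xi)=\exp\big(2(g^{-1}|\xi)-|g|\big).$$
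This is a positive Lipschitz function of $\xi$. It obeys the chain rule, and
$$\rho(g\xi,g\eta)^2=|g'|(\xi)\,|g'|(\eta)\,\rho(\xi,\eta)^2. \tag{1}$$
Let $Q$ be the Hausdorff dimension of $\rho$. The $Q$-dimensional Hausdorff measure $\nu$ is finite, nonzero and nonatomic [Co, NS]. By (1), $\nu(gA)=\int_A|g'|^Q\,d\nu$.

**Lemma 2.1.** *There is $c>0$ such that for each $\xi\in\partial G$ and $0<r\le1$ there is $g=g_{\xi,r}\in G$ with the following properties.*

(a) *$c/r\le|g'|\le1/(cr)$ on the closed ball of radius $r$ about $\xi$.*

(b) *As $r\to0$, we have $g^{-1}\to\xi$, and $\liminf\rho(g\xi,g\eta)\ge c$ for every $\eta\neq\xi$.*

*Proof.* Choose $g^{-1}$ on a rough geodesic ray from the identity to $\xi$, with $|g|=\log(1/r)+O(1)$. If $\rho(\xi,\eta)\le r$ then $(g^{-1}|\eta)=|g|+O(1)$, which gives (a). For any $\eta\ne\xi$, formula (1) gives
$$\rho(g\xi,g\eta)=\exp\big((g^{-1}|\xi)-|g|\big)\,\exp\big((g^{-1}|\eta)-(\xi|\eta)\big).$$
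The first factor is bounded below by a uniform constant, and the second tends to $1$. ∎

### Dendrites

A *dendrite* is a compact, connected, locally connected metric space $D$ with no simple closed curve. Any two points are joined by a unique arc. The components of $D-\{x\}$ are the *directions* at $x$, and their number is the *order* of $x$. *End points* have order one, and *branch points* have order at least three. We use the following standard facts; see [Na, chapters X and XIII].

* **(D1)** For each $\delta>0$ there is a finite set $V\subset D$ meeting every connected set of diameter at least $\delta$.
* **(D2)** For a subcontinuum $T$, the map $r_T:D\to T$ sending $x$ to the first point of $T$ on an arc from $x$ to $T$ is continuous. If $T_k$ increases and has dense union, then $r_{T_k}$ tends uniformly to the identity.
* **(D3)** Let $f$ be a continuous map from $D$ to a metric space. Collapsing each component of each fiber of $f$ yields a dendrite, on which $f$ induces a light map.

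### Free-by-cyclic groups

Let $G=F\rtimes_\varphi\mathbb Z$ be hyperbolic. It acts on $\partial F$, the stable letter acting by $\varphi$. Fix a basis of $F$.

For $h\in F-\{1\}$, consider the pairs $(a,aw)$, where $a\in F$ and $w$ is a cyclically reduced conjugate of some $\varphi^n(h)$, $n\ge0$. Let $\Lambda_h$ be the set of pairs of distinct points of $\partial F$ which are limits of such pairs. The union $\Lambda$ of the $\Lambda_h$ is Mitra's ending lamination for one end of $\mathbb Z$.

**Theorem 2.2.** (1) (Mitra [Mi1, Mi2]) *The inclusion $F\to G$ extends to a continuous equivariant map $\partial F\to\partial G$, which identifies the two points of each pair in $\Lambda$.*

(2) (Field [Fi]) *The quotient of $\partial F$ by the equivalence relation generated by $\Lambda$ is a dendrite.*

**Corollary 2.3.** *The group $G$ acts on a dendrite which has a continuous equivariant map to $\partial G$.*

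*Proof.* It suffices to show that $\Lambda$ is $G$-invariant. It is clearly $F$-invariant.

If $w$ is cyclically reduced, bounded cancellation gives $\varphi^{\pm1}(w)=uw'u^{-1}$, with $w'$ cyclically reduced and $|u|$ bounded independently of $w$. So the image of $(a,aw)$ under $\varphi^{\pm1}$ is boundedly close to the pair $(a',a'w')$, where $a'=\varphi^{\pm1}(a)u$. Along a sequence of pairs converging to two distinct boundary points, $n$ tends to infinity. Hence $\varphi^{\pm1}(\Lambda_h)\subset\Lambda_h$. ∎

## 3. Periodic branch points

The following lemma lets us enlarge any small configuration to a definite size.

**Lemma 3.1.** *Let $Y$ be a compact metric $G$-space and $f:Y\to\partial G$ a continuous equivariant map. There is $\delta>0$ with the following property. Let $y\in Y$, $\xi=f(y)$ and $g_n=g_{\xi,1/n}$. If $y\in\overline A$ and $f$ is not constant on $A$, then $\operatorname{diam}(g_nA)\ge\delta$ for all large $n$.*

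*Proof.* Choose $\delta$ so that points at distance less than $\delta$ have images at distance less than $c/2$. Take $a\in A$ with $f(a)\ne\xi$. By Lemma 2.1(b), $\rho(f(g_ny),f(g_na))>c/2$ for large $n$. Hence $d(g_ny,g_na)\ge\delta$. ∎

**Proof of Theorem B.** Let $\delta$ be given by Lemma 3.1, let $V$ be given by (D1), and put $K=|V|$. Since $f$ is onto, $D$ is not a point.

*Fibers.* Let $x_1,\dots,x_m$ be distinct points of $f^{-1}(\xi)$. Choose pairwise disjoint arcs $A_i$ containing $x_i$. As $f$ is light, Lemma 3.1 applies to each of them, with the same sequence $g_n$. For large $n$, the disjoint connected sets $g_nA_i$ all meet $V$. So $m\le K$.

*Orders.* Let $U_1,\dots,U_m$ be distinct directions at $x$, and put $\xi=f(x)$. Each $U_i$ is connected, has more than one point, and has $x$ in its closure. Again the disjoint sets $g_nU_i$ all meet $V$ for large $n$. So $m\le K$.

*Branch points.* Let $B$ be the set of points at which at least three directions meet $V$. Such a point is the center of the tripod spanned by three points of $V$. Therefore $B$ is finite.

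If $x$ is any branch point, the previous paragraph shows that $g_nx\in B$ for all large $n$. So every orbit of branch points meets $B$, and there are finitely many such orbits.

Since $g_n^{-1}\to f(x)$, infinitely many of the $g_n$ are distinct. Thus $g_nx=g_lx$ for some $g_n\ne g_l$, and the stabilizer of $x$ is nontrivial. It fixes $f(x)$, so it is infinite cyclic. ∎

## 4. The contour of a dendrite

Suppose all points of a dendrite $D$ have finite order. A *ribbon structure* in $D$ is a choice of cyclic order of the directions at each point. There is a choice to be made only at branch points.

**Proposition 4.1.** *Let a group act on a nondegenerate dendrite $D$, preserving a ribbon structure. Then it acts on a circle $C$, preserving orientation, and there is a continuous equivariant map $\pi:C\to D$ such that $|\pi^{-1}(x)|$ is the order of $x$, for every $x$.*

*Proof.* Call a nondegenerate finite tree $T\subset D$ *inner* if it contains no end point of $D$. The group permutes the inner trees.

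Choose a dense sequence of distinct points $p_0,p_1,\dots$, none an end point. For $k\ge1$ let $T_k$ be the tree spanned by $p_0,\dots,p_k$. It is inner. A point which is not an end point has two directions, and both are open, so it lies on some arc $[p_i,p_j]$. Therefore every inner tree is contained in some $T_k$.

Let $T$ be inner and $x\in T$. The directions at $x$ which meet $T$ are cyclically ordered. A *corner* of $T$ at $x$ is the angle from one of these directions to the next. There is exactly one corner at $x$ if $x$ is an extremity of $T$. The set $C_T$ of all corners is an oriented circle, namely the boundary of a thin ribbon neighborhood of $T$. Sending a corner to its vertex defines a continuous map $\pi_T:C_T\to T$.

If $T\subset T'$, define $C_{T'}\to C_T$ as follows.

* A corner of $T'$ at a point of $T$ goes to the corner of $T$ containing it.
* A corner at $x\notin T$ goes to the corner of $T$ at $r_T(x)$ which contains the direction of $x$.

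This map just collapses the arcs of $C_{T'}$ which run around the components of $T'-T$. It is a monotone surjection of degree one, and it covers $r_T$. These maps are compatible with composition.

Let $C$ be the inverse limit of the circles $C_T$, over all inner trees. The group acts on $C$. The limit can be computed along the cofinal sequence $T_k$. A monotone surjection of circles is a uniform limit of homeomorphisms, so $C$ is a circle by Brown's theorem [Bro]. It inherits an invariant orientation.

For $z=(z_T)\in C$, put $x_k=\pi_{T_k}(z_{T_k})$. Then $r_{T_k}(x_l)=x_k$ for $l\ge k$. By (D2), $x_k$ converges uniformly in $z$, so its limit $\pi(z)$ is continuous. It is the unique point satisfying
$$r_T(\pi(z))=\pi_T(z_T)\quad\text{for every inner tree }T.$$
Hence $\pi$ is equivariant.

It remains to count preimages. Suppose $x$ has order $m\ge2$. Every large enough inner tree contains $x$ and meets all $m$ directions at $x$. The bonding maps between such trees are bijections on the corners at $x$. So $x$ has exactly $m$ preimages.

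Suppose $x$ is an end point. Given $T$, choose an inner tree $T'\supset T$ with $r_{T'}(x)\notin T$. It follows that $\pi(z)=x$ forces $z_T$ to be the corner at $r_T(x)$ containing the direction of $x$. These corners are compatible, so $x$ has exactly one preimage. ∎

**Lemma 4.2.** *Let $G$ act on a circle $C$, preserving orientation, and let $\gamma:C\to\partial G$ be continuous, equivariant and light. Then the action is faithful and minimal.*

*Proof.* The action is faithful because $\gamma$ is onto.

Suppose $Z$ is a nonempty, closed, invariant, proper subset of $C$, and let $J$ be a component of $C-Z$. The stabilizer $H$ of $J$ fixes an end point of $J$, hence it fixes a point of $\partial G$. So the limit set of $H$ has at most two points.

Take any $z\in J$ and let $g_n=g_{\gamma(z),1/n}$. By Lemma 3.1, $g_nJ$ has diameter at least $\delta$ for large $n$. Only finitely many components of $C-Z$ are that large. So along a subsequence $g_nJ=g_{n_0}J$ for a fixed $n_0$. The elements $g_n^{-1}g_{n_0}$ belong to $H$ and converge to $\gamma(z)$.

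Thus $\gamma(J)$ is contained in the limit set of $H$. Being connected, it is a single point. This contradicts lightness. ∎

**Proof of Theorem C.** Let $f:D\to\partial G$ be the given map. The collapse in (D3) is $G$-equivariant, so we may assume that $f$ is light. Let $K$ bound the orders of points and the cardinalities of fibers, as in Theorem B.

Let $x_1,\dots,x_s$ represent the orbits of branch points, with stabilizers $\langle h_i\rangle$. The element $h_i^{K!}$ fixes every direction at $x_i$. By $(*)$, taking intersections and normal cores, there is a normal subgroup $G'$ of finite index with
$$G'\cap\langle h_i\rangle\subset\langle h_i^{K!}\rangle\quad\text{for all }i.$$
As $G'$ is normal, the stabilizer in $G'$ of any branch point fixes all directions at that point.

Choose a cyclic order at one point of each $G'$-orbit of branch points, and translate it by $G'$. This gives a well defined $G'$-invariant ribbon structure.

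Proposition 4.1 now provides an action of $G'$ on a circle $C$, and the equivariant surjection
$$\gamma=f\circ\pi:C\to\partial G=\partial G'.$$
It is at most $K^2$-to-one, hence light. By Lemma 4.2 the action is faithful and minimal. ∎

**Proof of Theorem A.** By Corollary 2.3 and Theorem C, we only need to verify $(*)$.

If $h$ projects to $k\ne0$ in $\mathbb Z$, use the preimage of $km\mathbb Z$.

If $h\in F$, M. Hall's theorem gives a finite index subgroup of $F$ containing $h^m$ and none of $h,\dots,h^{m-1}$. It contains a characteristic subgroup $F_0$ of finite index in $F$. Then $F_0\rtimes_\varphi\mathbb Z$ has finite index in $G$ and meets $\langle h\rangle$ only in powers of $h^m$. ∎

## 5. Smoothing the action

Replace $G$ by the finite index subgroup just constructed, with the restricted metric. In this section and the next, $G$ acts minimally on $C$ preserving orientation, and $\gamma:C\to\partial G$ is equivariant and uniformly finite-to-one.

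**Proof of Corollary D.** For a Borel set $A\subset C$ put
$$\mu(A)=\int_{\partial G}\big|A\cap\gamma^{-1}(\xi)\big|\,d\nu(\xi).$$
The integrand is Borel by the Lusin–Novikov theorem. So $\mu$ is a finite, nonzero, nonatomic measure. Equivariance gives
$$\mu(gA)=\int_A(|g'|\circ\gamma)^Q\,d\mu. \tag{2}$$
The support of $\mu$ is invariant, so by minimality it is all of $C$.

Parametrize $C$ by $\mu$. By (2), each $g$ is a $C^1$ diffeomorphism with derivative $(|g'|\circ\gamma)^Q$. Since $|g'|$ is positive and Lipschitz, it remains to show that $\gamma$ is Hölder.

By uniform continuity there is $\kappa>0$ such that every arc whose image has diameter at least $c$ has measure at least $\kappa$. Let $I$ be a closed arc, $r=\operatorname{diam}\gamma(I)>0$, $\xi\in\gamma(I)$ and $g=g_{\xi,r}$. Lemma 2.1(a) and (1) show that $\gamma(gI)$ has diameter at least $c$. Using (2) we get
$$\kappa\le\mu(gI)\le(cr)^{-Q}\mu(I).$$
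Hence $r\le c^{-1}\kappa^{-1/Q}\mu(I)^{1/Q}$, and we may take $\alpha=1/Q$. ∎

## 6. Anosov flows from free group automorphisms

Let $\partial^2G$ be the space of pairs of distinct points of $\partial G$. The group acts on $\partial^2G\times\mathbb R$ by
$$g(\xi,\eta,t)=\Big(g\xi,\ g\eta,\ t+\tfrac12\log\frac{|g'|(\eta)}{|g'|(\xi)}\Big). \tag{3}$$
This action is free, proper and cocompact. Translation in $t$ induces the *geodesic flow* in the quotient $\mathcal G$, and this flow has a dense orbit [Min, Ta]. The space $\mathcal G$ of a finite index subgroup finitely covers that of the whole group. So it suffices to prove Theorem E for the subgroup.

**Proof of Theorem E.** Let
$$W=\{(x,y,t)\in C\times C\times\mathbb R:\ \gamma x\ne\gamma y\}.$$
The group acts diagonally on $(x,y)$, and on $t$ by (3) with $\xi=\gamma x$, $\eta=\gamma y$. The map
$$(x,y,t)\mapsto(\gamma x,\gamma y,t)$$
is equivariant, proper, onto and uniformly finite-to-one. Hence $G$ acts freely, properly and cocompactly on $W$, preserving orientation.

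So $W/G$ is a closed orientable $3$-manifold. Translation in $t$ defines a nonsingular flow $\Phi$ in it, which projects to the geodesic flow. Let $M$ be a component of $W/G$ containing a lift of a dense orbit. Its image in $\mathcal G$ is compact, so it is all of $\mathcal G$. We show that $\Phi$ is a transitive topological Anosov flow in $M$.

Fix a compact set $Y\subset W$ whose interior meets every $G$-orbit. For $w=(x,y,t)\in W$ and a closed arc $A\subset C$ containing $x$, define
$$N(w,A)=\sup_{x'\in A}\ e^t\,\frac{\rho(\gamma x,\gamma x')}{\rho(\gamma x',\gamma y)}\in[0,\infty].$$
This quantity has four properties.

* By (1) and (3), $N(gw,gA)=N(w,A)$.
* $N(\Phi_sw,A)=e^sN(w,A)$.
* $N(w,A)>0$ if $A$ is not a point, because $\gamma$ is light.
* $N(w,A)\le1$ if $w\in Y$ and $A$ is shorter than a fixed constant.

*Claim.* For small $\epsilon$, suppose two orbits stay $\epsilon$-close in forward time, up to reparametrization. Then their nearby lifts $w=(x,y,t)$ and $w'=(x',y',t')$ satisfy $x=x'$.

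Suppose $x\ne x'$. For each $s\ge0$ choose $k\in G$ with $k\Phi_sw$ in the interior of $Y$. The points $kx$ and $kx'$ bound a short arc, whose length tends to zero with $\epsilon$. Its preimage under $k$ is one of the two arcs between $x$ and $x'$; call it $A_s$.

Only finitely many $g\in G$ satisfy $gY\cap Y\ne\emptyset$. So for small $\epsilon$ the arc $A_s$ does not depend on the choice of $k$. It is then locally constant in $s$, hence equal to a fixed arc $A$. We obtain
$$e^sN(w,A)=N(k\Phi_sw,kA)\le1\quad\text{for all }s\ge0.$$
This contradicts $N(w,A)>0$, and proves the claim.

Exchanging $x$ with $y$ and $t$ with $-t$, the same argument shows that orbits which stay close in backward time satisfy $y=y'$. Therefore $\Phi$ is expansive.

By Inaba–Matsumoto [IM] and Paternain [Pa], the local stable and unstable sets of a nonsingular expansive flow in a closed $3$-manifold form transverse foliations. The only possible singularities are finitely many closed orbits with at least three prongs. By the claim, each local stable set of $\Phi$ lies in a surface $x=\text{const}$. So there are no singular orbits, and $\Phi$ is a topological Anosov flow.

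By (1) and (2), the measure
$$\rho(\gamma x,\gamma y)^{-2Q}\,d\mu(x)\,d\mu(y)\,dt$$
is invariant under $G$ and under the flow. It induces a finite invariant measure of full support in $M$. Thus every point is nonwandering, and since $M$ is connected, $\Phi$ is transitive [BM].

Finally, Shannon [Sh] proved that a transitive topological Anosov flow in a closed orientable $3$-manifold is orbit equivalent to a smooth Anosov flow. Composing this equivalence with the projection $M\to\mathcal G$ finishes the proof. ∎

## 7. Groups without invariant Peano curves

Let $P$ be a Rips complex of $G$ with large parameter. Then $X=P/G$ is a finite $K(G,1)$. By Bestvina and Mess [BeM], $\partial G$ is a $Z$-set in $\overline P=P\cup\partial G$. That is, there is a homotopy $H_t:\overline P\to\overline P$ with $H_0$ the identity and $H_t(\overline P)\subset P$ for $t>0$.

**Lemma 7.1.** *If there is a continuous equivariant map $P\to\partial G$, then $\chi(G)=0$.*

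*Proof.* The map is a section $\sigma$ of the bundle $(P\times\overline P)/G\to X$, taking values in the boundary of each fiber. It is therefore at positive distance from the diagonal section.

Cover $X$ by finitely many trivializing open sets, with a subordinate partition of unity $\psi_i$. In each of these sets in turn, apply $H_{\epsilon\psi_i}$ to the section. The result takes all its values in $P$. For small $\epsilon$ it still misses the diagonal.

We have produced an equivariant map $u:P\to P$ without fixed points. Since $P$ is contractible, $u$ is equivariantly homotopic to the identity. The index of the fixed point class in $X$ determined by a lift to $P$ is invariant under such homotopies [Ji]. This index is $\chi(X)$ for the identity and $0$ for $u$. ∎

**Proof of Theorem F.** Suppose the Euler class is torsion. Then it is the Bockstein of a homomorphism $G\to\mathbb Q/\mathbb Z$, whose kernel has finite index. Replace $G$ by this kernel. The Euler characteristic is still nonzero, and the Euler class now vanishes.

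The flat circle bundle $(P\times S^1)/G\to X$ therefore has a section, that is, a continuous equivariant map $P\to S^1$. Composing it with the Peano curve contradicts Lemma 7.1.

Now let $G$ be the fundamental group of a closed Cayley hyperbolic manifold. Then $\chi(G)\ne0$, by Hirzebruch proportionality. By Vogan and Zuckerman [VZ], the real cohomology of $G$ agrees with that of the compact Cayley plane in degrees less than four. Hence $H^2(G;\mathbb R)=0$. The same holds for every finite index subgroup of $G$.

An invariant Peano curve for such a subgroup would give an orientation preserving one, after passing to index at most two. Its Euler class would be torsion, which is impossible by the first part. ∎
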